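# No self-contact and global regularity for a vesicle in two-dimensional Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** A planar vesicle is a closed inextensible curve with bending energy, carried by a Stokes fluid. We prove that it cannot touch itself in finite time. Consequently, every embedded non-circular initial curve in $H^k$, $k>3/2$, generates a unique global solution, smooth for $t>0$. There is no smallness or symmetry assumption, the two viscosities may differ, and any linear ambient flow is allowed. The proof adapts the lubrication test function that Bukal, Kukavica, Li and Muha used for a plate above a flat wall.

## 1. Introduction

### The problem

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. A *vesicle* is a counterclockwise $C^1$ embedding $X:\mathbb T\to\mathbb R^2$ with $|X_s|=1$. Write
$$\Gamma=X(\mathbb T),\quad \tau=X_s,\quad n=\tau^\perp,\quad \nu=-n,\quad X_{ss}=\kappa n,\quad E=\tfrac12\int_{\mathbb T}\kappa^2\,ds,$$
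where $(a,b)^\perp=(-b,a)$. The viscosity $\mu$ equals $\mu_->0$ inside $\Gamma$ and $\mu_+>0$ outside. The stress is $\Sigma=2\mu e(u)-pI$, with $e(u)$ the symmetric gradient.

Fix a trace-free matrix $A$. The equations for $X,u,p$ and the tension $\sigma$ are
$$
\begin{gathered}
\operatorname{div}\Sigma=0,\quad \operatorname{div}u=0\ \text{ off }\Gamma,\qquad u\text{ is continuous},\\
(\Sigma_--\Sigma_+)\nu=F:=-(\kappa_{ss}+\tfrac12\kappa^3)n+(\sigma\tau)_s,\\
X_t=u\circ X,\qquad |X_s|=1,\\
u-A\mathbf x=O(|\mathbf x|^{-1}),\qquad |\nabla u-A|+|p|=O(|\mathbf x|^{-2})\quad\text{at infinity}.
\end{gathered}\tag{1}
$$
Equivalently, $F=-X_{ssss}+((\sigma-\frac32\kappa^2)\tau)_s$. This is the standard two-dimensional model of vesicles and red blood cells [VGZB, KLMR].

A solution is *smooth* if $X$ is a smooth family of vesicles and, at each time, $\sigma$ is smooth and $u,p$ are smooth up to $\Gamma$ from both sides. The enclosed area $\mathcal A\le\pi$ is conserved. A circle therefore stays a circle, and we assume $\mathcal A<\pi$.

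### Previous results

For equal viscosities and $A=0$, Kuo, Lai, Mori and Rodenberg [KLMR] showed that the tension is uniquely determined unless $\Gamma$ is a circle. García-Juárez, Kuo and Mori [GKM] proved local well-posedness and smoothing, and studied the long-time behaviour numerically. Köhne and Lengeler [KL] proved local well-posedness in three dimensions.

There are global results for related problems. Li [Li] treats extensible strings with bending near a circle. Ohm [Oh] treats a nonlocal model evolution for a filament. For open inextensible filaments in planar Stokes flow, Zhou [Zh] proves global existence for small data and for energy below $\pi^2/4$. He also shows that any finite-time breakdown must involve loss of the arc-chord condition.

The obstacle for large data is self-contact. The energy controls $\nabla u$ only in $L^2_tL^2_{\mathbf x}$, which does not by itself keep two arcs apart.

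Contact has been excluded for an elastic *graph above a fixed flat wall*. Grandmont and Hillairet [GH] did this for a damped beam, and Liu [Liu] for an undamped beam. Bukal, Kukavica, Li and Muha [BKLM] did it for a plate in three dimensions, under additional regularity assumptions.

### New results

With $|s-s'|$ denoting distance on $\mathbb T$, put
$$\Theta_X(s)=\sup_{s'\ne s}\frac{|s-s'|}{|X(s)-X(s')|}.$$
Thus $\|\Theta_X\|_\infty$ is the arc-chord constant.

**Theorem 1 (global regularity).** *Let $0<\varepsilon\le\frac14$, and let $X_0\in H^{3/2+2\varepsilon}$ be a non-circular vesicle. For all $\mu_\pm>0$ and all trace-free $A$, problem (1) has a unique solution $X\in C([0,\infty);H^{3/2+2\varepsilon})$ with $X(0)=X_0$ that is smooth for $t>0$. In particular, $X(t)$ is embedded for all $t$.*

**Theorem 2 (quantitative separation).** *If $X_0\in H^2$ and $A=0$, then*
$$\|\Theta_{X(t)}\|_\infty\le C e^{Ct}\,\|\Theta_{X_0}\|_\infty^6\qquad(t\ge0),\tag{2}$$
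*where $C$ depends only on $\mu_\pm$, $\mathcal A$ and an upper bound for $E(X_0)$. For general $A$, (2) holds on every interval $[0,T]$, with $C$ depending also on $|A|$ and $T$.*

To our knowledge, both theorems are new even for $\mu_+=\mu_-$ and $A=0$. We do not treat inertia or several vesicles, and we do not claim separation uniformly in time.

### The method

The key idea of [BKLM], which goes back to [GH] in two dimensions, is to test the equations with a Poiseuille field whose trace on the plate is the Laplacian of the height $h$. Viscosity then produces the time derivative of the thin-film entropy $\int 1/h$, and bending has a favourable sign.

Here there is no wall. Many arcs may approach one another while sliding and rotating, and there is an unknown nonlocal tension. We add three ingredients.

1. The stream function of the test field interpolates between the *tangent angles* of neighbouring arcs. Bending then has a favourable sign on all arcs at once.
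2. The entropy is weighted by the length elements of both arcs. By inextensibility, the leading sliding and rotation terms cancel.
3. A maximum principle shows that a self-touching limit of vesicles is never a critical point of length under incompressible deformations. This controls the mean tension up to contact.

## 2. Energy and local coordinates

### Energy

In Sections 2–4 we use a translating frame in which $\int X\,ds=0$, and call $X$ *centred*. Then $\int u\circ X\,ds=0$ and $|X|\le\pi$. The only change in (1) is that $u-A\mathbf x$ tends to a constant at infinity. Put
$$\mathbb B=\{|\mathbf x|<10\},\qquad D(t)=\|\nabla u(t)\|_{L^2(\mathbb B)}.$$
For every compactly supported, divergence-free Lipschitz field $w$,
$$\int_{\mathbb R^2}2\mu\, e(u):\nabla w=\int_{\mathbb T}F\cdot (w\circ X)\,ds.\tag{3}$$

By cutting off a stream function, choose a smooth divergence-free field $b_A$, linear in $A$, that vanishes in $\mathbb B$ and equals $A\mathbf x$ for $|\mathbf x|\ge20$. Multiply the equation for $v=u-b_A$ by $v$. Since $E'=-\int F\cdot X_t$, we obtain
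$$E'+\int2\mu|e(v)|^2=-\mu_+\int\nabla(b_A-A\mathbf x):\nabla v .$$
Since $2\int|e(v)|^2=\int|\nabla v|^2$, it follows that
$$E'+\tfrac12\min(\mu_-,\mu_+)\,D^2\le C(\mu_\pm)|A|^2.\tag{4}$$

### Boxes

Fix $\mathcal A\in(0,\pi)$ and $E_*>0$. Let $\mathcal V$ be the set of smooth centred vesicles with area $\mathcal A$ and $E\le E_*$. Its $C^1$ closure $\overline{\mathcal V}$ is compact and consists of unit-speed $H^2$ curves. These may have multiple points. All tangents at a multiple point are parallel, because a transversal crossing would persist under $C^1$ perturbation.

A *box* is a rectangle $B=(-3r,3r)\times(-r,r)\subset\mathbb B$ in some positively oriented orthonormal coordinates $(x,y)$. Its *core* is $(-r/2,r/2)^2$.

The box is *adapted* to a curve $Y$ if $Y^{-1}(\overline B)$ consists of $m\ge1$ disjoint closed arcs, called *strands*, which parametrize graphs
$$y=f_i(x),\quad |x|\le3r,\qquad |f_i|<r/2,\quad |f_i'|<1.$$
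An *atlas* for $Y$ is a finite family of adapted boxes whose cores cover $Y(\mathbb T)$. An atlas for $Y$ is also an atlas for all $C^1$-close curves, with the same numbers of strands.

We orient strands by increasing $x$ and write
$$J_i=\sqrt{1+f_i'^2},\qquad \theta_i=\arctan f_i',\qquad \kappa_i=f_i''/J_i^3,\qquad h_j=f_{j+1}-f_j.$$

Every point of a curve $Y\in\overline{\mathcal V}$ is the centre of a small adapted box in which $f_i(0)=f_i'(0)=0$ for all $i$. We say that this box is *based* at the point. The strands of embedded approximations are ordered, so we may label those of $Y$ with $f_1\le\dots\le f_m$.

## 3. A self-touching vesicle can be stretched

**Lemma 3.** *For every $Y\in\overline{\mathcal V}$ there is a divergence-free $v\in C_c^\infty(\mathbb B;\mathbb R^2)$ with $\int Y_s\cdot(v\circ Y)_s\,ds\neq0$.*

*Proof.* Suppose not, and let $\Gamma=Y(\mathbb T)$. Cutting off stream functions, we see that the measure $v\mapsto\int Y_{ss}\cdot v(Y)\,ds$ annihilates all smooth divergence-free fields. It therefore equals $\nabla P$ for some $P\in BV_{\rm loc}$.

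The function $P$ is constant on each component of $\mathbb R^2\setminus\Gamma$. Normalize it to vanish on the unbounded one. Testing with $v=\mathbf x$ gives $\int P=\pi$.

*Step 1: $P$ attains its maximum.* Work in a box based at a point of $\Gamma$. There $\partial_yP=\sum_i\kappa_i(x)\,\delta_{y=f_i(x)}$. Hence, for a constant $P_0$,
$$P=P_0+\sum_i\kappa_i(x)\mathbf 1_{\{y>f_i(x)\}}.$$
Set $P_j=P_0+\kappa_1+\dots+\kappa_j$. Then $P_m$ is constant. For $1\le j<m$, the function $P_j$ is constant on each component of $\{h_j>0\}$. At interior zeros of $h_j$ we have $h_j'=0$, and $h_j''=0$ almost everywhere on its zero set.

Let $\beta$ be the indicator of $(\max(P_0,P_m),\infty)$, and put
$$G=\sum_{j=1}^{m-1}\beta(P_j)h_j.$$
Each summand is $h_j$ restricted to a union of components of $\{h_j>0\}$. It is therefore in $H^2$, with second derivative $\beta(P_j)h_j''$. Summation by parts gives
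$$G''=-\sum_{i=1}^mJ_i^3\big(\beta(P_i)-\beta(P_{i-1})\big)(P_i-P_{i-1})\le0.$$
So $G$ is concave and nonnegative, and $G(0)=0$. Thus $G\equiv0$, which means $P\le\max(P_0,P_m)$ in the box.

Finitely many such boxes cover $\Gamma$, and every component of $\mathbb R^2\setminus\Gamma$ meets one of them. Hence $P$ attains its maximum $M$ on some component $\Omega$. Since $M>0$, this component is bounded.

*Step 2: the shape of $\Omega$.* Consider any box based at a point of $\Gamma$. For $1\le j<m$ and almost every $x$, either $h_j(x)>0$ and $P_j(x)\le M$, or $\kappa_j(x)=\kappa_{j+1}(x)$ and $P_j=\frac12(P_{j-1}+P_{j+1})$. The discrete maximum principle gives $P_j\le M$ almost everywhere, for all $j$.

Suppose $P_j=M$ on a component $I$ of $\{h_j>0\}$, with $1\le j<m$. Then $\kappa_{j+1}\le0\le\kappa_j$ on $I$, so $h_j$ is concave there. Since $h_j(0)=0$, the interval $I$ has an endpoint at which $h_j=h_j'=0$. This contradicts $h_j>0$ on $I$.

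Thus $\Omega$ meets the box only in $\{y<f_1\}$ or $\{y>f_m\}$. If it meets the first set, then $P_0=M$, so $f_1$ is concave and $f_1\le0$. If it meets the second, then likewise $f_m\ge0$. Therefore, inside the box, $\Omega$ does not meet the tangent line $\{y=0\}$.

*Step 3: $Y$ is embedded.* Fix $O\in\Omega$. Let $\rho(\alpha)$ be the distance from $O$ to the first point of $\Gamma$ on the ray of direction $\alpha$. By Step 2, this first intersection is transversal.

Take $X^k\in\mathcal V$ converging to $Y$ in $C^1$, and define $\rho_k$ in the same way. If $\alpha_k\to\alpha$, then $\rho_k(\alpha_k)\to\rho(\alpha)$: the lower bound follows from compactness and the upper bound from transversality. Consequently, for large $k$, all first intersections with $X^k(\mathbb T)$ are transversal, uniformly in $k$ and $\alpha$. The same two bounds then show that $\rho_k$ is continuous.

The radial graph of $\rho_k$ is a Jordan curve contained in the Jordan curve $X^k(\mathbb T)$, so the two coincide. Hence $X^k$ winds once around $O$, with $|\partial_s\arg(X^k-O)|\ge c>0$. Both properties pass to $Y$, so $Y$ is embedded.

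Now $P=M\mathbf 1_\Omega$, and $Y$ has constant curvature $M$. It is a circle of length $2\pi$, contradicting $\mathcal A<\pi$. ∎

The integral in Lemma 3 is continuous in $Y\in C^1$. Compactness and the Lebesgue number lemma give the following.

**Corollary 4.** *There are $\delta>0$ and finitely many pairs $(\mathcal B,v)$, with $v\in C_c^\infty(\mathbb B;\mathbb R^2)$ divergence-free, with this property. For each $X_*\in\mathcal V$, one pair satisfies, for all $X\in\mathcal V$ with $\|X-X_*\|_{C^1}<\delta$,*
$$\mathcal B\text{ is an atlas for }X,\qquad \int\tau\cdot(v\circ X)_s\,ds\ge1.\tag{5}$$

## 4. The distance estimate

**Proposition 5.** *Let $X$ be a smooth centred solution on $[0,T]$ with area $\mathcal A<\pi$ and $\sup E+\int_0^TD^2\le E_*$. Then (2) holds on $[0,T]$ with $C=C(\mathcal A,E_*,\mu_\pm)$.*

All constants in this section depend only on $\mathcal A,E_*,\mu_\pm$. Until §4.4 we work on a time interval on which one pair from Corollary 4 satisfies (5).

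In each box, order the strands as $f_1<\dots<f_m$, and set $f_0=-r$ and $f_{m+1}=r$. *Gap $j$* is the region $f_j<y<f_{j+1}$. Its viscosity is a constant $\mu_j\in\{\mu_-,\mu_+\}$. Gaps with $1\le j<m$ are *inner*. The two outer gaps have width at least $r/2$.

Fix $\phi=\phi_B\in C_c^\infty(-r,r)$ with $0\le\phi\le1$ and $\phi=1$ on $[-r/2,r/2]$. Define
$$S=3+\sum_{B\in\mathcal B}\sum_{j=1}^{m-1}\mu_j\int\phi\,\frac{J_jJ_{j+1}}{h_j}\,dx,\qquad N=1+\|\kappa_s\|_2,\qquad K=1+\|\kappa\|_\infty.$$
Since $\|\kappa\|_2\le C$, interpolation gives $K^2\le CN$.

### 4.1. Preliminary bounds

**Lemma 6.** *For every gap of width $h$, and $|x|\le r$,*
$$\int_{-r}^r\frac{dx}h\le CS,\qquad \frac1{h(x)}\le CS^3,\qquad h'(x)^2\le CKh(x).\tag{6}$$
*Moreover,*
$$C^{-1}S\le\|\Theta_X\|_1\le CS,\qquad \|\Theta_X\|_\infty\le CS^3.\tag{7}$$

The last two bounds in (6) are local forms of estimates in [GH, BKLM, Liu].

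*Proof.* Only inner gaps need consideration. If $|x|\le r$, points of different strands above $x$ are at arc distance at least $2r$. So $1/h_j(x)\le C\Theta_X(s)$ when $X(s)=(x,f_j(x))$.

Conversely, let $X(s)=(x,f_i(x))$ lie in a core. Points outside the box are at distance at least $r/2$ from it. On the same strand, the arc-chord ratio is at most $\sqrt2$. Points on another strand $i'$ are at distance at least $|f_{i'}(x)-f_i(x)|/\sqrt2$. Hence
$$\Theta_X(s)\le C\Big(1+\sum_{j=1}^{m-1}\frac1{h_j(x)}\Big).\tag{8}$$
Integration proves the $L^1$ bounds in (6) and (7).

Since $h>0$ and $\|h''\|_2\le C$, for $|x|\le r$ and $0\le l\le r$ we have
$$h(x\pm l)\le h(x+l)+h(x-l)\le2h(x)+Cl^{3/2}.$$
So $h\le Ch(x)$ on a subinterval of $[-r,r]$ of length $r(h(x)/r)^{2/3}$. This gives $h(x)^{-1/3}\le CS$, and (8) completes (7).

Finally, Taylor's formula and positivity give $0<h(x)-l|h'(x)|+CKl^2$. Take $l=|h'(x)|/(C'K)$ with $C'$ large. ∎

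Poincaré's inequality, the trace theorem on the strands, and $\int u\circ X=0$ give $\|u\|_{H^1(\mathbb B)}\le CD$. The one-dimensional embedding $H^{1/2}\subset L^q$ has norm $O(\sqrt q)$. Therefore
$$\|u\circ X\|_{L^q(\mathbb T)}\le C\sqrt q\,D\qquad(2\le q<\infty).\tag{9}$$

In gap $j$ we use the notation
$$h=h_j,\quad z=\frac{y-f_j}{h},\quad \mathsf T=(1,f_j'),\quad \mathsf N=(-f_j',1),\quad \chi(z)=3z^2-2z^3.$$
Differentiation gives
$$\nabla z=\frac{\mathsf N-zh'e_1}{h},\qquad |\nabla^2z|\le C\Big(\frac{|f_j''|+|f_{j+1}''|}{h}+\frac{|h'|}{h^2}\Big).\tag{10}$$

### 4.2. The tension

**Lemma 7.** $\ \|\sigma\|_2\le C(1+S^{1/2}D)$.

*Proof.* Fix a box, a strand $i$, and a smooth function $g$ on $[-3r,3r]$. Put
$$\Phi(x,y)=-\phi(x)\int_x^{x+y-f_i(x)}\frac{g(x')}{J_i(x')}\,dx'.$$
Since $\|f_i''\|_2\le C$,
$$|\Phi|\le C\|g\|_\infty|y-f_i|,\qquad |\nabla\Phi|\le C\|g\|_\infty,\qquad \|\nabla^2\Phi\|_{L^2(B)}\le C\|g\|_{H^1}.$$

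Let $\eta$ equal $\chi(z)$ in gap $i-1$, equal $1-\chi(z)$ in gap $i$, and vanish elsewhere. The field $w=\nabla^\perp(\eta\Phi)$ is Lipschitz, divergence-free and supported in $\overline B$. It equals $\phi g\,(1,f_i')/J_i$ on strand $i$ and vanishes on the other strands. By (10), in gap $j\in\{i-1,i\}$,
$$|\nabla w|\le|\nabla^2\Phi|+C\|g\|_\infty\big(h_j^{-1}+|f_j''|+|f_{j+1}''|\big).$$
Thus $\|\nabla w\|_2\le CS^{1/2}\|g\|_{H^1}$ by (6).

Let $\varpi(s)$ be the sum of the values of $\phi_B$ at $X(s)$, over the boxes containing $X(s)$. Then $\varpi\ge1$ and $\|\varpi\|_{C^1}\le C$. Given $g\in C^\infty(\mathbb T)$, apply the construction to $\pm g/\varpi$ on every strand, with the sign fixed by its orientation, and add the results. This gives a field with
$$w\circ X=g\tau,\qquad \|\nabla w\|_2\le CS^{1/2}\|g\|_{H^1}.$$
By (3), $|\int\sigma g_s|\le CS^{1/2}D\|g\|_{H^1}$. Writing $\bar\sigma$ for the mean of $\sigma$, we conclude that $\|\sigma-\bar\sigma\|_2\le CS^{1/2}D$.

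Now use the field $v$ from (5) in (3):
$$\int\sigma\,\tau\cdot(v\circ X)_s=-\int2\mu e(u):\nabla v-\int X_{ss}\cdot(v\circ X)_{ss}+\tfrac32\int\kappa^2\,\tau\cdot(v\circ X)_s.$$
The right side is $O(1+D)$. By (5), $|\bar\sigma|\le C(1+D+\|\sigma-\bar\sigma\|_2)$. ∎

### 4.3. The lubrication test field

In a box, set $\Psi_i=\phi\,\theta_i$ for $1\le i\le m$, and $\Psi_0=\Psi_{m+1}=0$. Then
$$\|\Psi_i'\|_\infty\le CK,\qquad \|\Psi_i''\|_2\le CN.\tag{11}$$
In gap $j$ define
$$Q=\Psi_{j+1}-\Psi_j,\qquad \psi=\Psi_j+Q\,\chi(z),\qquad w=\nabla^\perp\psi,$$
and extend $w$ by zero outside the box. Since $\chi'(0)=\chi'(1)=0$, the field $w$ is Lipschitz and divergence-free. It equals $(0,\Psi_i')$ on strand $i$. In the outer gaps, $\|\nabla w\|_2\le CN$.

**Lemma 8.** *In every inner gap,*
$$\Big|\int_{\text{gap }j}2e(u):\nabla w+6\frac d{dt}\int\phi\frac{J_jJ_{j+1}}{h_j}\,dx\Big|\le CD\big(NS^{1/2}+S\sqrt{\log S}\big).$$

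*Proof.* Write $f=f_j$, $J_-=J_j$, $J_+=J_{j+1}$ and $a=J_-J_+$. Put $\hat u(x,z)=u(x,f+zh)$ and
$$U_-=\hat u_1(x,0),\quad U_+=\hat u_1(x,1),\quad \bar U=\int_0^1\hat u_1\,dz,\quad V=\bar U-\tfrac12(U_-+U_+).$$
Let $\omega(x)=\int_f^{f+h}|\nabla u|\,dy$. It bounds the oscillation of $\hat u(x,\cdot)$, and hence $|V|$ and $|U_\pm-\bar U|$. By Cauchy–Schwarz and (6),
$$K\int_{-r}^r\frac{\omega}{h}\,dx\le CKS^{1/2}D\le CNS^{1/2}D.\tag{12}$$
We write $\simeq$ for equality up to $O(NS^{1/2}D)$.

*Step 1: the entropy.* Incompressibility gives $h_t+(h\bar U)'=0$. On each strand, the material label $s(x,t)$ satisfies $s_t+U_\pm s_x=0$ and $|s_x|=J_\pm$. Hence $\partial_tJ_\pm+(U_\pm J_\pm)'=0$. Integrating by parts,
$$\frac d{dt}\int\frac{\phi a}h=\int U_-J_-\Big(\frac{\phi J_+}h\Big)'+U_+J_+\Big(\frac{\phi J_-}h\Big)'-h\bar U\Big(\frac{\phi a}{h^2}\Big)'.$$
The right side expands to
$$2\int\frac{\phi ah'V}{h^2}+\int\frac\phi h\big[(U_--\bar U)J_-J_+'+(U_+-\bar U)J_+J_-'\big]+\int\frac{\phi'a}h(U_+-\bar U)+\int\frac{\phi'a}hU_-.$$
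The two middle integrals are $\simeq0$ by (12). By Hölder's inequality, (6) and (9), the last is bounded by
$$C\|U_-\|_q\,\|1/h\|_1^{1-1/q}\,\|1/h\|_\infty^{1/q}\le C\sqrt q\,D\,S^{1+2/q},$$
with norms taken on $(-r,r)$. Choosing $q=2\log S$ gives
$$\frac d{dt}\int\frac{\phi a}h\simeq2\int\frac{\phi ah'V}{h^2}+O\big(DS\sqrt{\log S}\big).\tag{13}$$

*Step 2: the viscous term.* We have $|Q|\le|h'|\le2$ and $|Q'|\le CK$. By (6), also $|Qh'|\le CKh$. Differentiating $\psi$ twice and using (10), we find
$$\nabla w=-\frac{Q\chi''(z)}{h^2}\,\mathsf T\otimes\mathsf N+R,\qquad |R|\le C\Big(|\Psi_j''|+|\Psi_{j+1}''|+\frac Kh\Big).$$
The remainder is supported in $|x|\le r$. By (6) and (11), its $L^2$ norm on the gap is at most $CNS^{1/2}$, so its contribution is $\simeq0$.

Write $\partial_{\mathsf T}=\mathsf T\cdot\nabla$ and $\partial_{\mathsf N}=\mathsf N\cdot\nabla$. We have $\partial_{\mathsf N}=J_-^2\partial_y-f'\partial_{\mathsf T}$, and $\operatorname{div}u=0$ gives $\mathsf T\cdot\partial_yu=J_-^2\partial_yu_1-f'\partial_{\mathsf T}u_1$. Therefore
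$$2e(u):\mathsf T\otimes\mathsf N=\mathsf T\cdot\partial_{\mathsf N}u+\mathsf N\cdot\partial_{\mathsf T}u=J_-^4\,\partial_yu_1+b\cdot\partial_{\mathsf T}u,$$
where $b=(-3f'-f'^3,\,1-f'^2)$.

We claim that $b\cdot\partial_{\mathsf T}u$ contributes $\simeq0$. Indeed, $\partial_{\mathsf T}u=\partial_x\hat u-zh'\partial_yu$. The second part is controlled by (12), because $|Qh'|/h^2\le CK/h$. After integration by parts in $x$, the first part contributes
$$\int\Big(\frac{Qb}h\Big)'\cdot\int_0^1\chi''\hat u\,dz\,dx.$$
Here $|(Qb/h)'|\le CK/h$, and the inner integral is $O(\omega)$ because $\int_0^1\chi''=0$. So (12) proves the claim.

Finally, $\chi''=6-12z$ gives $\int_0^1\chi''\partial_z\hat u_1\,dz=12V$. Hence
$$\int_{\text{gap }j}2e(u):\nabla w\simeq-12\int\frac{QJ_-^4V}{h^2}\,dx.$$
Since $\theta_{j+1}-\theta_j=h'/J_-^2+O(h'^2)$ and $J_+=J_-+O(|h'|)$, we have
$$QJ_-^4=\phi ah'+O(\phi h'^2)=\phi ah'+O(\phi Kh).$$
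The error contributes $\simeq0$ by (12). Comparison with (13) proves the lemma. ∎

### 4.4. Proof of Proposition 5

Insert $w$ into (3). The bending force does not depend on orientation. On strand $i$, oriented by increasing $x$, we have $w\cdot n=(\phi\theta_i)_s$ and $\partial_s\theta_i=\kappa$. Its bending contribution is therefore
$$-\int(\kappa_{ss}+\tfrac12\kappa^3)(\phi\theta_i)_s\,ds=\int\phi\kappa_s^2+\int\kappa_s(2\phi_s\kappa+\phi_{ss}\theta_i)-\tfrac12\int\kappa^3(\phi\theta_i)_s.$$
Since $|\phi_{ss}|\le C(1+|\kappa|)$ and $K^2\le CN$, the last two integrals are $O(N)$. By (11) and Lemma 7, the tension contributes at most
$$\Big|\int\sigma\,\tau\cdot(w\circ X)_s\Big|\le CN(1+S^{1/2}D).$$

Sum over the boxes, and use Lemma 8 and $\varpi\ge1$:
$$6S'+\|\kappa_s\|_2^2\le C\big(N+NS^{1/2}D+DS\sqrt{\log S}\big).$$
Young's inequality absorbs the factors $N$. Dividing by $S$, we obtain
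$$(\log S)'\le C\big(1+D^2+D\sqrt{\log S}\big).\tag{14}$$

It remains to account for changes of atlas. At every time some pair satisfies (5), so (9) gives $\|X_t\|_2\le CD$ on all of $[0,T]$. Interpolating with the $H^2$ bound,
$$\|X(t)-X(t')\|_{C^1}\le C\|X(t)-X(t')\|_2^{1/4}\le C|t-t'|^{1/8}.$$
By Corollary 4, a single pair works on any time interval of a fixed length $1/C$.

Put $\ell(t)=\log\|\Theta_{X(t)}\|_1\ge1$. By (7), $|\ell-\log S|\le C$ for each atlas. Integrating (14) over consecutive intervals gives
$$\ell(t)\le\ell(0)+C(1+t)+C\int_0^tD\sqrt\ell.$$
Let $L(t)=\sup_{[0,t]}\ell$. The last term is at most $C\sqrt{tL(t)}\le\frac12L(t)+Ct$. Hence $L(t)\le2\ell(0)+C(1+t)$. By (7), $\|\Theta_{X(t)}\|_\infty\le Ce^{3\ell(t)}$, which proves (2). ∎

## 5. Local theory and proof of the theorems

We need a local theory below the energy space that allows unequal viscosities and ambient flow. As in [GKM], we use the tangent angle.

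**Proposition 9.** *Under the assumptions of Theorem 1, there is a unique solution in the stated class on some interval $[0,T]$. The time $T$ can be chosen uniformly for vesicles near $X_0$ in $H^{3/2+2\varepsilon}$.*

*Proof.* Identify $\mathbb R^2$ with $\mathbb C$. Write $\langle\cdot\rangle$ for the mean on $\mathbb T$, and let $\Lambda=|\partial_s|$, with $\Lambda^{-1}=0$ on constants.

Write $\tau=e^{i(s+\vartheta)}$, with $\vartheta\in H^{1/2+2\varepsilon}$ real. For general $\vartheta$, let $X$ be the mean-zero primitive of $\tau-\langle\tau\rangle$. The formulas below then make sense for all $\vartheta$ near the angle of a vesicle. We recover the closure condition $\langle\tau\rangle=0$ at the end.

*Step 1: layer potentials.* Put $d=X(s)-X(s')$ and $\zeta=d/\bar d$. The Stokes single layer with density $q$ has trace $\mathcal Sq$. At unit viscosity, its interior and exterior tractions are $(\frac12+\mathcal K)q$ and $(-\frac12+\mathcal K)q$, where
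$$\mathcal Sq=\frac1{4\pi}\int\Big(-q\log|d|+\frac{q+\zeta\bar q}2\Big)ds',\qquad \mathcal Kq=-\frac1{2\pi}\int\Big(q\,\partial_s\arg d+\frac{\partial_s\zeta}{2i}\,\bar q\Big)ds'.$$
It has the decay required in (1) if $\langle q\rangle=0$. These facts and Green's identity hold for Lipschitz curves and $q\in H^{-1/2}$ [MW].

Let $Z=d/(e^{is}-e^{is'})$. The mode $e^{iks}$ of $X$ contributes to $Z$ exactly $|k|$ Fourier modes on $\mathbb T^2$. Their frequencies are $O(|k|)$ and have coordinate sum $k-1$. By orthogonality,
$$\|Z\|_{H^{1+2\varepsilon}(\mathbb T^2)}\le C\|X\|_{H^{3/2+2\varepsilon}}.$$

For a counterclockwise embedding, $Z$ is symmetric, never vanishes, and has degree zero on the diagonal. So it has a continuous logarithm. Since $H^{1+2\varepsilon}(\mathbb T^2)$ is an algebra, $\log Z$ and $\zeta=-e^{i(s+s')}Z/\bar Z$ belong to it and depend smoothly on $\vartheta$.

A kernel in $H^{1+2\varepsilon}(\mathbb T^2)$ maps $H^{-1/2-\varepsilon}$ to $H^{1/2}$, by Cauchy–Schwarz on Fourier coefficients. Also $\partial_s\arg d=\frac12+\partial_s\arg Z$. Thus
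$$\mathcal S-\tfrac14\Lambda^{-1}:H^{-1/2-\varepsilon}\to H^{1/2},\qquad \mathcal K:H^{-1/2-\varepsilon}\to H^{-1/2}\tag{15}$$
are bounded and depend smoothly on $\vartheta$.

*Step 2: the two viscosities.* Multiply the pressure of the single layer by $\mu_\pm$ on each side. Its traction jump is then $\mathcal Lq$, where
$$\mathcal L=\bar\mu+(\mu_--\mu_+)\mathcal K,\qquad \bar\mu=\tfrac12(\mu_-+\mu_+).$$
The interior traction has mean zero, so $\langle\mathcal Lq\rangle=\mu_+\langle q\rangle$.

Suppose $\mathcal Lq=0$ at a vesicle. Then $\langle q\rangle=0$, and Green's identity shows that the velocity vanishes. The exterior traction then vanishes, hence so does the interior traction, and $q=0$. By (15) and the Fredholm alternative, $\mathcal L$ is invertible on $H^{-1/2}$ and on $H^{-1/2-\varepsilon}$.

Put $\mathcal M=\mathcal S\mathcal L^{-1}$ and $c=1/(4\bar\mu)$. By (15), $\mathcal M-c\Lambda^{-1}$ maps $H^{-1/2-\varepsilon}$ to $H^{1/2}$. The Stokes problem in (1), whose solution is unique by Green's identity, gives
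$$u\circ X=AX+\mathcal M(F-F_A),\qquad F_A=(\mu_--\mu_+)(A+A^{T})\nu.$$

*Step 3: the tension.* We have $F=(\tau\xi)_s$, with $\xi=\lambda-i\vartheta_{ss}$ and $\lambda=\sigma-\kappa^2/2$. The equation $\tau_t=(u\circ X)_s$ becomes
$$i\vartheta_t=-c\Lambda\xi+\mathcal R\xi+g,\tag{16}$$
where
$$\mathcal R\xi=-c\bar\tau[\Lambda,\tau]\xi+\bar\tau\,\partial_s(\mathcal M-c\Lambda^{-1})\partial_s(\tau\xi),\qquad g=\bar\tau\,\partial_s(AX-\mathcal MF_A).$$
Both $\mathcal R:H^{1/2-\varepsilon}\to H^{-1/2}$ and $g\in H^{-1/2}$ depend smoothly on $\vartheta$. For the commutator, use $\big||j|-|k|\big|\le|j-k|$ and the product estimate $H^{-1/2+2\varepsilon}\cdot H^{1/2-\varepsilon}\subset H^{-1/2}$.

The real part of (16) is an equation for $\lambda$ with operator $c\Lambda-\operatorname{Re}\mathcal R:H^{1/2}\to H^{-1/2}$. This operator is Fredholm of index zero. We show that it is injective at a non-circular vesicle, as in [KLMR].

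Pairing the homogeneous equation with $\lambda$ shows that the flow driven by $(\lambda\tau)_s$ has zero dissipation. Hence $(\lambda\tau)_s=P\nu$ for a constant $P$, that is, $\lambda\tau=-iPX+c_0$. If $P\ne0$, then $X-x_0$ is everywhere normal to the curve for some $x_0$, so $X$ is a circle. Thus $P=0$, and $\lambda\tau=c_0$ forces $\lambda=0$.

Eliminating $\lambda$ from the imaginary part of (16) gives
$$\vartheta_t+c\Lambda^3\vartheta=\mathcal N(\vartheta):=\mathcal N_1(\vartheta)\vartheta_{ss}+\mathcal N_0(\vartheta).\tag{17}$$
Here $\mathcal N_1(\vartheta):H^{1/2-\varepsilon}\to H^{-1/2}$ and $\mathcal N_0(\vartheta)\in H^{-1/2}$ depend smoothly on $\vartheta$ in an open subset of $H^{1/2+2\varepsilon}$. This subset contains the angles of all non-circular vesicles in $H^{3/2+2\varepsilon}$.

*Step 4: the fixed point.* Let $\gamma=\frac23-\varepsilon$, and use the norm
$$\sup_{0<t\le T}\big(\|\vartheta(t)\|_{H^{1/2+2\varepsilon}}+t^\gamma\|\vartheta(t)\|_{H^{5/2-\varepsilon}}\big).$$
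For small $T$, on a small ball around $e^{-ct\Lambda^3}\vartheta_0$, the map $\vartheta\mapsto t^\gamma\mathcal N(\vartheta)$ is bounded and Lipschitz into $L^\infty_tH^{-1/2}$.

The semigroup maps $H^{-1/2}$ to $H^{1/2+2\varepsilon}$ with norm $O(t^{-(1+2\varepsilon)/3})$, and to $H^{5/2-\varepsilon}$ with norm $O(t^{-1+\varepsilon/3})$. The Duhamel integral therefore gains a factor $T^{\varepsilon/3}$ in both parts of the norm. Contraction gives existence, uniqueness in the weighted class, continuous dependence, and a locally uniform $T$.

*Step 5: smoothness.* We use Angenent's parameter argument [An]. The construction is invariant under shifts of $s$. Hence $\alpha t+\vartheta(s+\alpha t,\beta t)$ solves
$$\tilde\vartheta_t+\beta c\Lambda^3\tilde\vartheta=\beta\mathcal N(\tilde\vartheta)+\alpha(1+\tilde\vartheta_s)$$
with the same initial value. The contraction for this equation is smooth in $(\alpha,\beta)$ near $(0,1)$, because $(t\Lambda^3)^ke^{-\beta ct\Lambda^3}$ obeys the same semigroup bounds. Its fixed point is therefore smooth in $(\alpha,\beta)$. Evaluating at a point shows that $\vartheta$ is smooth for $t>0$.

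For $t>0$, the kernels $\log Z$ and $\zeta$ are then smooth and $\mathcal R$ has order zero. So $\lambda$ and $q$ are smooth, and $u,p$ are smooth up to $\Gamma$.

By (16), $\tau_t$ is an $s$-derivative, so $\langle\tau\rangle=0$ persists. The mean position is recovered from
$$\tfrac d{dt}\langle X\rangle=A\langle X\rangle+\langle\mathcal M(F-F_A)\rangle,$$
whose forcing is $O(t^{-\gamma})$. This yields a solution of (1).

Finally, any solution in the class of Theorem 1 lies in the weighted class when restarted at a time $t_0>0$. Letting $t_0\to0$ and using continuous dependence proves uniqueness. ∎

**Proof of Theorem 1.** Suppose the maximal existence time $T^*$ is finite, and fix $t_0\in(0,T^*)$. By (4), $\sup E+\int D^2$ is finite on $[t_0,T^*)$. Proposition 5 then bounds the arc-chord constant uniformly on this interval.

The centred curves $X(t)$, $t_0\le t<T^*$, are bounded in $H^2$, hence precompact in $H^{7/4}$. Every limit has unit speed, finite arc-chord constant and area $\mathcal A<\pi$. It is therefore a non-circular vesicle. Proposition 9 with $\varepsilon=\frac18$ gives a common existence time for all these curves. Restarting near $T^*$ extends the smooth solution beyond $T^*$, a contradiction. ∎

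**Proof of Theorem 2.** By Theorem 1 with $\varepsilon=\frac14$, the solution is continuous in $H^2$ at $t=0$. By (4), Proposition 5 applies on $[t_0,T]$ with $E_*=C(\mu_\pm)\big(E(X_0)+|A|^2T\big)$. This is independent of $T$ when $A=0$. The arc-chord constant is continuous on $C^1$ embeddings, so letting $t_0\to0$ gives (2). ∎
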